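\documentclass[11pt,a4paper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
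\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Bulk-edge correspondence for strong and weak SPT phases\\ of two-dimensional quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the edges of two-dimensional SPT phases with a finite on-site symmetry group $G$ are protected. If two short-range entangled states are joined by a $G$-invariant gapped ground state, then their $H^3(G,\TT)$-valued indices are equal. If the states are also invariant under translations along the interface, then their $H^2(G,\TT)$-valued indices are equal too. In particular, a system with a non-trivial index has no symmetric gapped ground state on a half-plane. The bulk need not be exactly solvable, and the interactions at the edge can be arbitrarily strong. The main step is to show that a gapped interface has the split property once the two bulks are disentangled.
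\end{abstract}

\section{Introduction}

Symmetry-protected topological (SPT) phases go back to Gu and Wen \cite{GW}. In 2011, Chen, Liu and Wen \cite{CLW} built two-dimensional models labelled by $H^3(G,\TT)$. They argued that a non-trivial label shows itself at the edge of a sample, which must be gapless unless the symmetry $G$ is broken. Levin and Gu \cite{LG} supported this with a braiding argument, and Else and Nayak \cite{EN} explained how to read off the label from the action of $G$ on the edge. Similar protection is expected for weak phases, such as stacks of SPT chains, when the edge is translation invariant \cite{CGLW,Cheng}.

The bulk labels now have rigorous definitions. Call a state short-range entangled (SRE) if a locally generated automorphism maps it to a product state. Ogata \cite{Ogata} assigned to each $G$-invariant SRE state $\omega$ on $\ZZ^2$ a class $\Index_{2D}(\omega)\in H^3(G,\TT)$; see also \cite{Sopenko}. Jappens \cite{Jappens} found a second class $\Index(\omega)\in H^2(G,\TT)$ for states that are invariant under vertical translations. The completeness of the $H^3$ classification has been proved for states with symmetric entanglers \cite{BDDC}. These results concern states on the whole plane. They leave open the property for which the phases were singled out in the first place.

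\begin{conjecture}\label{conj}
Let a system on a half-plane have the SRE state $\omega$ as its bulk. If $\Index_{2D}(\omega)\neq0$, the system has no $G$-invariant gapped ground state. If $\Index(\omega)\neq0$, it has no gapped ground state that is invariant under both $G$ and the translations along the edge.
\end{conjecture}

The conjecture is understood when the edge is a spin chain in its own right. This happens for exactly solvable models, whose bulk can be frozen out. One can then use the theorems of Lieb--Schultz--Mattis type of \cite{OTT,KS}. A general representative of a phase has a non-zero correlation length, and its edge does not decouple from the bulk. There is then no chain on which $G$ acts, and the one-dimensional area law behind these theorems is not available.

We prove conjecture \ref{conj} for general bulk states. More generally, we show that both indices take the same value on the two sides of any symmetric gapped interface. The argument has three steps.
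\begin{enumerate}
\item We disentangle the two bulks, ignoring the symmetry. The gap forces the resulting state to approach a product state faster than any power of the distance to the interface.
\item We show that this state has bounded entanglement across a cut transverse to the interface. The cut is infinitely long and the Hamiltonian couples its two sides everywhere. However, far from the interface each coupling is dominated by an on-site operator of almost zero expectation. Replacing the couplings by these operators leaves a one-dimensional problem.
\item Bounded entanglement allows a symmetry defect line to cross the interface. Each index can be computed in a von Neumann algebra attached to either half of that line, and the two answers must match.
\end{enumerate}

Section \ref{sec:setup} fixes the setting and recalls the indices. Section \ref{sec:results} states the results and relates them to earlier work. Step 1 is section \ref{sec:decay}, step 2 takes up sections \ref{sec:var} and \ref{sec:split}, and step 3 takes up sections \ref{sec:cones} and \ref{sec:match}. Section \ref{sec:proofs} completes the proofs.

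\section{Setup and definitions}\label{sec:setup}

We write sites of $\ZZ^2$ as $z=(z_1,z_2)$ and use the maximum norm $|z|$. The ball of radius $r$ around $z$ is $B_r(z)$, and $\Lambda_n=B_n(0)$. The half-planes $L,R,U,D$ are given by $z_1<0$, $z_1\ge0$, $z_2\ge0$ and $z_2<0$. For an integer $s\geq1$ and $\sigma\in\{L,R\}$ we define the horizontal cones
\begin{equation}
\Gamma_s^\sigma=\{z\in\sigma:\ |z_2|\le s(|z_1|+1)\},\qquad \Gamma_s=\Gamma_s^L\cup\Gamma_s^R .
\end{equation}
The symbol $\eps(r)$ denotes a non-increasing function that decays faster than every power of $r$. Both $\eps$ and the constant $C$ may change from line to line. They may depend on the given states and interactions, but never on a site or a region.

\subsection{The quasi-local algebra}

Let $\cA$ be the quasi-local $C^*$-algebra with on-site space $\CC^d$, $d\ge2$. For $X\subset\ZZ^2$, let $\cA_X$ be the subalgebra supported in $X$ and $\EE_X:\cA\to\cA_X$ the trace-preserving conditional expectation. Automorphisms of $\cA_X$ are extended to $\cA$ by the identity. A unitary representation of a finite group $G$ on $\CC^d$ defines the on-site action $\beta_g$ and its restrictions $\beta_g^X$. The upward translation is $\tau$.

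A unitary $W$ \emph{implements} an automorphism $\gamma$ in a representation $\pi$ if $\Ad(W)\circ\pi=\pi\circ\gamma$. The GNS representation of a state $\varphi$ is $\pi_\varphi$, and $\varphi\cong\varphi'$ denotes unitary equivalence. We omit $\pi_\varphi$ when an observable acts on a vector.

A family $(A_z)_{z\in\ZZ^2}$ in $\cA$ is \emph{anchored} if it is bounded and $\norm{A_z-\EE_{B_r(z)}A_z}\le\eps(r)$. A single element $A$ is \emph{almost local} if $\norm{A-\EE_{\Lambda_r}A}$ decays faster than every power.

\subsection{Interactions and locally generated automorphisms}

As in \cite{Ogata,Jappens}, let $F_\phi(r)=e^{-r^\phi}(1+r)^{-4}$. An \emph{interaction} assigns a self-adjoint $\Phi(Z)\in\cA_Z$ to each finite set $Z$, in such a way that for some $0<\phi<1$
\begin{equation}
\sum_{Z\ni z,z'}\norm{\Phi(Z)}\le CF_\phi(|z-z'|)\qquad\text{for all }z,z'.
\end{equation}
The elements $\Phi_z=\sum_{Z\ni z}\Phi(Z)/|Z|$ form an anchored family. We put $\delta_\Phi(A)=\sum_z[\Phi_z,A]$ and write $\gamma^\Phi_t$ for the dynamics. A \emph{locally generated automorphism} (LGA) is the time-one map of a time-dependent interaction with uniform $C$ and $\phi$. The LGAs form a group that contains the on-site automorphisms.

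We fix a pure product state $\omega_0=\bigotimes_z\proj0_z$ and put $n_z=1-\proj0_z$. A state is SRE if it equals $\omega_0\circ\alpha$ for an LGA $\alpha$.

We use Lieb--Robinson bounds in the following form \cite[sections 3 and 4]{NSY}. If $\gamma_t$ is generated by a possibly time-dependent interaction, there is a $v_0>0$ such that, for all $X,Y\subset\ZZ^2$ and $A\in\cA_X$,
\begin{equation}\label{eq:LR}
\norm{\gamma_t(A)-\EE_Y\gamma_t(A)}\le Ce^{v_0|t|}\norm A\sum_{z\in X,\,z'\notin Y}F_\phi(|z-z'|).
\end{equation}
A bound of the same form holds for $\norm{\gamma_t(A)-\gamma'_t(A)}$ if the generators of $\gamma$ and $\gamma'$ have the same terms inside $Y$.

\subsection{Gapped ground states}

A state $\psi$ is a \emph{gapped ground state} of $\Phi$ if there is a $\Delta>0$ such that, for all local $A$,
\begin{equation}\label{eq:gap}
\psi(A^*\delta_\Phi(A))\ge\Delta\big(\psi(A^*A)-|\psi(A)|^2\big).
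\end{equation}
With $\Delta=0$ this is the definition of a ground state. Condition \eqref{eq:gap} says that the GNS Hamiltonian satisfies $H_\psi\Omega=0$ and $H_\psi\ge\Delta(1-\proj\Omega)$, where $\Omega$ is the cyclic vector. It implies that $\psi$ is pure, because $e^{itH_\psi}\in\pi_\psi(\cA)''$ \cite[proposition 5.3.19]{BR}. The interaction may have other ground states.

Choose a real Schwartz function $f$ with $\int f=1$ whose Fourier transform is supported in $(-\Delta,\Delta)$, and set $\cF_\Phi(A)=\int f(t)\gamma_t^\Phi(A)\,dt$. The next lemma is standard; its last item is due to Kitaev \cite[appendix D]{Kitaev}.

\begin{lemma}\label{lem:filter}
\leavevmode
\begin{enumerate}
\item LGAs and the maps $\cF_\Phi$ send anchored families $(A_z)$ to anchored families. If two generating interactions have the same terms inside $B_r(z)$, the two images of $A_z$ differ by at most $\eps(r)$.
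\item If $\psi$ satisfies \eqref{eq:gap}, then $\cF_\Phi(A)\Omega=\psi(A)\Omega$ for all $A\in\cA$.
\item In that case $k_z=\cF_\Phi(\Phi_z)-\psi(\Phi_z)$ satisfies $k_z\Omega=0$, and for almost local $A$
\[\sum_z\psi(A^*k_zA)\ge\Delta\big(\psi(A^*A)-|\psi(A)|^2\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, replace $A_z$ by $\EE_{B_{r/2}(z)}A_z$ and use \eqref{eq:LR} with $Y=B_r(z)$. The error is $\eps(r)$ for $|t|\le(r/2)^\phi/(2v_0)$. Larger $|t|$ contribute $\eps(r)$ to $\cF_\Phi$ because $f$ is Schwartz. Item 2 holds because $\int f(t)e^{itH_\psi}dt=\proj\Omega$.

For item 3, approximation by $\EE_{\Lambda_r}A$ shows that almost local elements lie in the domain of the generator of $\gamma^\Phi$ and satisfy \eqref{eq:gap}. They are preserved by $\gamma_t^\Phi$, so
\[\sum_z[\gamma^\Phi_t(\Phi_z),A]=\gamma^\Phi_t\delta_\Phi\gamma^\Phi_{-t}(A)=\delta_\Phi(A).\]
By \eqref{eq:LR}, the sum of the norms of these commutators grows at most polynomially in $t$. We may therefore integrate against $f$ and obtain $\sum_z[k_z,A]=\delta_\Phi(A)$. Finally, $\psi(A^*k_zA)=\psi(A^*[k_z,A])$ by item 2.
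\end{proof}

\subsection{The two indices}\label{sec:indices}

Let $\omega$ be a $G$-invariant SRE state. We recall the constructions of \cite[sections 2, 3 and 5]{Ogata} and \cite{Jappens}, written directly in the irreducible representation $\pi_\omega$. There are an $s$ and automorphisms $\eta_g^\sigma\in\Aut(\cA_{\Gamma_s^\sigma})$ such that
\begin{equation}\label{eq:hat}
\hat\beta_g=\eta_g^L\eta_g^R\beta_g^U\qquad\text{satisfies}\qquad\omega\circ\hat\beta_g\cong\omega .
\end{equation}
Define
\begin{equation}\label{eq:xikappa}
\xi^\sigma_{g,h}=\eta_g^\sigma\beta_g^U\eta_h^\sigma(\beta_g^U)^{-1}(\eta^\sigma_{gh})^{-1},\qquad
\kappa_g^\sigma=\tau^{-1}\eta_g^\sigma\beta_g^{\sigma\cap U}\tau(\beta_g^{\sigma\cap U})^{-1}(\eta_g^\sigma)^{-1}.
\end{equation}
After increasing $s$, these also lie in $\Aut(\cA_{\Gamma_s^\sigma})$. They satisfy
\begin{equation}\label{eq:factor}
\hat\beta_g\hat\beta_h\hat\beta_{gh}^{-1}=\xi^L_{g,h}\xi^R_{g,h},\qquad
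\tau^{-1}\hat\beta_g\tau\hat\beta_g^{-1}=\kappa_g^L\kappa_g^R .
\end{equation}
In $\pi_\omega$, the automorphisms $\hat\beta_g$ and $\xi^\sigma_{g,h}$ have implementers $W_g$ and $u_\sigma(g,h)$. If $\omega\circ\tau=\omega$, then $\tau$ and $\kappa_g^\sigma$ have implementers $v$ and $K_g^\sigma$. Put
\begin{align}
c_3^\sigma(g,h,k)&=u_\sigma(g,h)\,u_\sigma(gh,k)\,u_\sigma(g,hk)^*\,\Ad(W_g)\big(u_\sigma(h,k)^*\big),\label{eq:c3}\\
c_2^\sigma(g,h)&=K_g^\sigma\Ad(W_g)\Big(K_h^\sigma\Ad(W_hW_{gh}^*)\big((K_{gh}^\sigma)^*\big)\Big)\,u_\sigma(g,h)\,v^*u_\sigma(g,h)^*v .\label{eq:c2}
\end{align}
Then $c_3^R$ and $c_2^R$ are cocycles with values in the unit circle $\TT$, and
\[\Index_{2D}(\omega)=[c_3^R]\in H^3(G,\TT),\qquad\Index(\omega)=[c_2^R]\in H^2(G,\TT).\]
These classes do not depend on any of the choices. They are additive under stacking and vanish for $G$-invariant product states \cite{Ogata,Jappens}. The formulas show that passing to a subgroup of $G$ restricts the classes.

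\section{Results}\label{sec:results}

\subsection{Statement of the results}

\begin{definition}\label{def:interface}
Let $\omega_-$ and $\omega_+$ be gapped ground states of interactions $\Phi^-$ and $\Phi^+$. A \emph{gapped interface} between them is a gapped ground state $\psi$ of an interaction $\Phi$ such that:
\begin{enumerate}
\item there is an $r_0$ with $\Phi(Z)=\Phi^\pm(Z)$ whenever $Z\subset\{z:\pm z_1\ge r_0\}$;
\item for each $r$, the restriction of $\psi-\omega_\pm$ to $\cA_{B_r(z)}$ tends to zero in norm as $z_1\to\pm\infty$, uniformly in $z_2$.
\end{enumerate}
\end{definition}

The second condition says that $\psi$ has the intended bulk on each side. No rate of convergence is assumed. The condition is automatic for periodic interactions with a unique ground state, as the proof of theorem \ref{thm:edge} shows.

\begin{theorem}\label{thm:main}
Let $\omega_\pm$ be $G$-invariant SRE states and let $\psi$ be a $G$-invariant gapped interface between them.
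\begin{enumerate}
\item $\Index_{2D}(\omega_-)=\Index_{2D}(\omega_+)$.
\item If $\omega_-$, $\omega_+$ and $\psi$ are $\tau$-invariant, then also $\Index(\omega_-)=\Index(\omega_+)$.
\end{enumerate}
\end{theorem}

The analytic core of this theorem involves no symmetry. Write $\omega_\pm=\omega_0\circ\alpha_\pm$. Let $\alpha$ be the LGA generated by the terms of the generator of $\alpha_-$ that lie inside $L$, together with the terms of the generator of $\alpha_+$ that lie inside $R$.

\begin{theorem}\label{thm:split}
Let $\psi$ be a gapped interface between SRE states and put $\chi=\psi\circ\alpha^{-1}$. Then $\chi(n_z)\le\eps(|z_1|)$, and $\pi_\chi(\cA_U)''$ and $\pi_\chi(\cA_D)''$ are factors of type I.
\end{theorem}

An edge is an interface with the vacuum, so theorem \ref{thm:main} gives conjecture \ref{conj}. For periodic systems the statement is as follows. Here periodic means invariant under a finite-index group of translations.

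\begin{theorem}\label{thm:edge}
Let $\Phi$ be a periodic interaction with a unique ground state $\omega$, and assume that $\omega$ is gapped, SRE and $G$-invariant. Let $\Phi'$ be any interaction on the half-plane $R$ that has the same terms as $\Phi$ inside $\{z_1\ge r_0\}$ for some $r_0$. Let $\psi$ be a gapped ground state of $\Phi'$, and let $G_0\subset G$ be the subgroup that leaves $\psi$ invariant.
\begin{enumerate}
\item The restriction of $\Index_{2D}(\omega)$ to $G_0$ is zero.
\item If $\omega$ and $\psi$ are $\tau$-invariant, the restriction of $\Index(\omega)$ to $G_0$ is zero.
\end{enumerate}
\end{theorem}

Thus, if $\Index_{2D}(\omega)\neq0$, no $G$-invariant $\Phi'$ has a unique gapped ground state. Every gapped ground state must break $G$ down to a subgroup on which the index vanishes. There is also a statement in finite volume.

\begin{corollary}\label{cor:finite}
Let $\Phi$ and $\omega$ be as in theorem \ref{thm:edge}, with $\Phi$ of finite range. Let $H_n$ be Hamiltonians on the boxes $[0,n]\times[-n,n]$ whose terms are $G$-invariant, have uniformly bounded range and norm, and agree with those of $\Phi$ except within a fixed distance of the boundary. If $\Index_{2D}(\omega)\ne0$, the difference between the two lowest eigenvalues of $H_n$, counted with multiplicity, tends to zero.

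The same conclusion holds if $\Phi$ is $\tau$-invariant, $\Index(\omega)\neq0$, and the $H_n$ are periodic and translation invariant in the vertical direction.
\end{corollary}

\begin{remark}
For states with two translation symmetries, \cite{Jappens} defines an index in
\[H^3(G,\TT)\oplus H^2(G,\TT)\oplus H^2(G,\TT)\oplus H^1(G,\TT).\]
Applied to vertical and to horizontal edges, our results show that each of the first three components protects an edge. The fourth does not. Two product states with different on-site charges have different $H^1$-valued indices, and they are joined by a product state.
\end{remark}

We do not prove that equal indices guarantee a symmetric gapped interface, and we obtain no rate in corollary \ref{cor:finite}.

\subsection{Comparison with earlier work}

The closest earlier theorem is that of Kapustin and Sopenko \cite{KS}. It excludes symmetric gapped ground states for spin chains with an anomalous locality-preserving group action, and it extends \cite{CLW,EN,OTT}. Its two ingredients are the area law for chains \cite{Hastings} and the implication from the area law to the split property \cite{Matsui}. We follow the same overall plan, without a chain and without an action of $G$ on edge degrees of freedom. The works \cite{OgataBoundary,JST} attach algebraic data to the boundary of a two-dimensional state, whereas we constrain the spectrum of a given edge Hamiltonian.

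The two-dimensional area law of \cite{OpenAI} bounds an entropy by a constant times the length of the cut. It does not give theorem \ref{thm:split}, which needs a bound independent of that length. We do take an idea from that work: to maximize the norm of a vector over products of small powers of density matrices on nested regions, and to bound the energy of the maximizer. This device also appears in \cite{Storage}. Section \ref{sec:var} proves the version that we need. The reduction of the interface to such a problem, in sections \ref{sec:decay} and \ref{sec:split}, is what is new in steps 1 and 2.

Lemma \ref{lem:haag} is a form of the approximate Haag duality of \cite{OgataHaag}. Our use of quasi-equivalence on cones is close to that of \cite{SopenkoInv}.

\section{The interface approaches the bulk rapidly}\label{sec:decay}

In sections \ref{sec:decay} to \ref{sec:match}, $\psi$ is a gapped interface between the SRE states $\omega_\pm$, and $\alpha$ and $\chi$ are as in theorem \ref{thm:split}. We let $\Delta$ be the smallest of the three gaps and $\Omega$ the cyclic vector of $\pi_\chi=\pi_\psi\circ\alpha^{-1}$. Define
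\[P_{z,r}=\prod_{z'\in B_r(z)}(1-n_{z'}).\]
This is a minimal projection of $\cA_{B_r(z)}$, and
\begin{equation}\label{eq:minimal}
\norm{AP_{z,r}}^2=\omega_0(A^*A)\quad(A\in\cA_{B_r(z)}),\qquad 1-P_{z,r}\le\sum_{z'\in B_r(z)}n_{z'} .
\end{equation}

\begin{proposition}\label{prop:decay}
We have $\chi(n_z)\le\eps(|z_1|)$ for all $z$, and $\psi\circ\alpha_\pm^{-1}(n_z)\le\eps(|z_1|)$ when $\pm z_1\ge0$.
\end{proposition}
\begin{proof}
We treat $z_1\ge0$. By lemma \ref{lem:filter}, $\norm{\alpha^{-1}(n_z)-\alpha_+^{-1}(n_z)}\le\eps(z_1)$, so the two claims are equivalent. The family $\alpha_+^{-1}(n_z)$ is anchored and has zero expectation in $\omega_+$. The second condition of definition \ref{def:interface} therefore gives
\[p(t):=\sup_{z_1\ge t}\chi(n_z)\longrightarrow0\qquad(t\to\infty).\]

Consider the anchored self-adjoint families
\[A_z=\alpha\,\cF_\Phi\,\alpha^{-1}(n_z),\qquad A_z^+=\alpha_+\cF_{\Phi^+}\alpha_+^{-1}(n_z).\]
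Lemma \ref{lem:filter} gives $\norm{A_z-A_z^+}\le\eps(z_1)$, $A_z\Omega=\chi(n_z)\Omega$ and $\omega_0((A_z^+)^2)=0$. By the last identity and \eqref{eq:minimal}, applied to $\EE_{B_r(z)}A_z^+$, we have $\norm{A_z^+P_{z,r}}\le\eps(r)$. Hence, for $r\le z_1$,
\[\chi(n_z)\norm{P_{z,r}\Omega}=\norm{P_{z,r}A_z\Omega}\le\norm{A_zP_{z,r}}\le\eps(r).\]
Fix this function $\eps$. Bounding $\norm{P_{z,r}\Omega}$ from below by \eqref{eq:minimal}, we obtain for $r\le t$
\begin{equation}\label{eq:boot}
(2r+1)^2p(t-r)\le\tfrac34\quad\Longrightarrow\quad p(t)\le2\eps(r).
\end{equation}

Choose $r_1\geq1$ such that $2(4r+1)^2\eps(r)\le\frac34$ for all $r\ge r_1$. Then choose $t_1\ge r_1$ with $(2r_1+1)^2p(t_1-r_1)\le\frac34$. Put $r_{k+1}=2r_k$ and $t_{k+1}=t_k+r_{k+1}$. By induction, \eqref{eq:boot} gives $p(t_k)\le2\eps(r_k)$ for all $k$. Since $t_k\le t_1+2r_k$ and $p$ is non-increasing, $p$ decays faster than every power.
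\end{proof}

Let $h_z=\alpha(k_z)$, with $k_z$ as in lemma \ref{lem:filter}. This is an anchored self-adjoint family, and for local $A$
\begin{equation}\label{eq:parent}
h_z\Omega=0,\qquad\sum_z\chi(A^*h_zA)\ge\Delta\big(\chi(A^*A)-|\chi(A)|^2\big).
\end{equation}
The terms $h_z$ are not small far from the interface. The next lemma shows that they can nevertheless be traded for on-site terms.

\begin{lemma}\label{lem:onsite}
For $|z_1|$ large enough there is a finite linear combination $\bar h_z$ of the $n_{z'}$ such that
\[h_z\le\bar h_z+\eps(|z_1|),\qquad\chi(\bar h_z)\le\eps(|z_1|).\]
\end{lemma}
\begin{proof}
Put $t=\lfloor|z_1|/2\rfloor$ and $P_r=P_{z,r}$. By proposition \ref{prop:decay}, $\norm{(1-P_t)\Omega}\le\eps(t)$, so $\norm{P_t\Omega}\ge\frac12$ for large $|z_1|$. For $r\le t$ and $A\in\cA_{B_r(z)}$, minimality of $P_t$ gives $\norm{AP_t\Omega}=\norm{AP_r}\norm{P_t\Omega}$. Take $A=\EE_{B_r(z)}h_z$. Since $h_z\Omega=0$, we have $\norm{AP_t\Omega}\le\eps(r)+\eps(t)$. It follows that
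\[\norm{h_zP_r}\le\eps(r)\qquad(0\le r\le t).\]

The projections $Q_0=1-P_0$, $Q_r=P_{r-1}-P_r$ for $1\le r\le t$, and $Q_{t+1}=P_t$ are orthogonal and sum to one. By the last bound there is a rapidly decaying function $w\geq0$, independent of $z$, with $\norm{h_zQ_r}\le w(r)^2$. As $h_z$ is self-adjoint, $\norm{Q_rh_zQ_{r'}}\le w(r)w(r')$. The Cauchy--Schwarz inequality now gives
\[h_z\le\norm w_1\sum_{r=0}^{t+1}w(r)Q_r .\]
For $r\le t$ we have $Q_r\le\sum_{|z'-z|=r}n_{z'}$. So we can take $\bar h_z=\norm w_1\sum_{z'\in B_t(z)}w(|z'-z|)\,n_{z'}$. Its expectation is bounded by proposition \ref{prop:decay}.
\end{proof}

\section{A variational lemma}\label{sec:var}

This section is finite-dimensional. Let $\cK=\cK_1\otimes\dots\otimes\cK_q$, let $\cM_j$ be the algebra of operators on the first $j$ factors, and let $\cM_0=\CC$. Traces and Schatten norms $\norm\cdot_p$ of elements of $\cM_j$ are taken on $\cK_1\otimes\dots\otimes\cK_j$. For a unit vector $x$, let $S_j(x)$ be the entropy of its marginal on these factors.

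\begin{lemma}\label{lem:var}
Let $H=\sum_jH_j+\sum_iV_i$ be a finite sum of self-adjoint operators, with $H_j$ acting on $\cK_j$. Assume that each $V_i$ acts on some pair $\cK_j\otimes\cK_{j+1}$, and on $\cK_j$ only through a tensor factor of dimension at most $b$, where $b\ge2$. Let $H\zeta=E\zeta$ with $\norm\zeta=1$, and let $0<a_0\le1/(4\log b)$. Suppose that $\rho_j'\in\cM_j$ are density matrices with
\[\nu:=\norm{(\rho'_q)^{a_0/2}\cdots(\rho'_1)^{a_0/2}\zeta}>0 .\]
Then there is a unit vector $x\in\cK$ such that
\begin{equation}\label{eq:var}
\ip x{Hx}\le E+15\,(a_0\log b)^2\sum_i\norm{V_i},\qquad\sum_{j<q}S_j(x)\le1+\frac4{a_0}\log\frac1\nu .
\end{equation}
\end{lemma}
\begin{proof}
Put $\mu=1+(4/a_0)\log(1/\nu)$ and maximize the continuous function
\[e^{a\mu/2}\,\norm{\rho_q^{a/2}\cdots\rho_1^{a/2}\zeta}\]
over $a\in[a_0/2,a_0]$ and over density matrices $\rho_j\in\cM_j$. At $a=a_0/2$ it is at most $e^{a_0\mu/4}$, which is smaller than its value $e^{a_0\mu/2}\nu$ at $(a_0,\rho')$. A maximizer $(a,\rho)$ therefore has $a>a_0/2$. Set $p=2/a>2$ and $T_j=\rho_j^{a/2}$, so that $\norm{T_j}_p=1$. Define
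\[x_j=T_j\cdots T_1\zeta,\qquad N=\norm{x_q}>0,\qquad x=x_q/N,\qquad y_j=T_{j+1}\cdots T_qx/N,\]
with $x_0=\zeta$. Then $\ip{y_j}{x_j}=1$ for all $j$.

For arbitrary $T_j'\in\cM_j$ we have
\begin{equation}\label{eq:opt}
|\ip{y_q}{T_q'\cdots T_1'\zeta}|\le\prod_j\norm{T_j'}_p .
\end{equation}
Indeed, the unitary in the polar decomposition of $T_1'$ can be absorbed into $T_2'$, and so on. This reduces \eqref{eq:opt} to positive $T'_j$, for which it follows from maximality. Equality holds at $T'=T$.

\emph{The marginals of $x$.} The function $X\mapsto\Tr X^{p/2}$ is continuously differentiable on positive semidefinite matrices, with gradient $\frac p2X^{p/2-1}$. Hence, for $B\in\cM_j$ and complex $t$, both $(1+tB)T_j$ and $T_j(1+tB)$ have $p$-norm $1+\re(t\Tr\rho_jB)+o(t)$. Inserting these two variations in \eqref{eq:opt} gives
\[\ip{y_j}{Bx_j}=\Tr\rho_jB=\ip{y_{j-1}}{Bx_{j-1}}\qquad(B\in\cM_j).\]
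It follows that $\rho_q=\proj x$ and that $\rho_{j-1}$ is a partial trace of $\rho_j$. So $\rho_j$ is the marginal of $x$, and
\begin{equation}\label{eq:stat}
\ip{y_j}{Bx_j}=\ip x{Bx}\qquad(B\in\cM_{j+1},\ j<q).
\end{equation}

\emph{The entropy.} Since $a>a_0/2$, the logarithmic derivative of the maximized function with respect to $a$ is non-negative. With logarithms taken on supports, it equals
\[\frac\mu2+\frac12\sum_j\re\ip{y_j}{(\log\rho_j)x_j}=\frac\mu2-\frac12\sum_jS_j(x).\]
This is the second inequality in \eqref{eq:var}.

\emph{The kernels.} Let $1\le j<q$ and let $Q\in\cM_j$ project onto $\ker\rho_j$. Then $Qx=0$ and $T_{j+1}Q=0$. We claim that
\begin{equation}\label{eq:kernel}
\ip{y_j}{BQx_{j-1}}=0\qquad(B\in\cM_{j+1}).
\end{equation}
For $s>0$ take $T_j'=T_j+sQ$ and $T'_{j+1}=T_{j+1}(1+tBQ)$. Then $\norm{T_j'}_p=1+O(s^p)$. Also $\norm{T'_{j+1}}_p=1+O(|t|^2)$, because $T'_{j+1}(T'_{j+1})^*=T_{j+1}^2+|t|^2\,T_{j+1}BQB^*T_{j+1}$. Since $T'_{j+1}T'_j=T_{j+1}(T_j+stBQ)$, inequality \eqref{eq:opt} reads
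\[\big|1+st\ip{y_j}{BQx_{j-1}}\big|\le1+O(s^p)+O(|t|^2).\]
Take $|t|=s^{p/2}$ with a suitable phase and let $s\to0$. As $1+p/2<p$, this proves \eqref{eq:kernel}.

\emph{The energy.} Each term $V$ of $H$ lies in $\cM_{j+1}$ and commutes with $\cM_{j-1}$, for some $1\le j<q$. Take all powers of $\rho_j$ on its support and define the entire function
\[f_V(\lambda)=\ip x{\rho_j^\lambda V\rho_j^{-\lambda}x},\qquad f_V(0)=\ip x{Vx}.\]
By \eqref{eq:kernel} and \eqref{eq:stat},
\[\ip{y_q}{T_q\cdots T_1V\zeta}=\ip{y_j}{T_jV(1-Q)x_{j-1}}=\ip{y_j}{\rho_j^{a/2}V\rho_j^{-a/2}x_j}=f_V(a/2).\]
Summing over the terms and using $H\zeta=E\zeta$, we find
\begin{equation}\label{eq:energy}
\ip x{Hx}-E=\sum_V\big(f_V(0)-\re f_V(a/2)\big).
\end{equation}

If $V$ lies in $\cM_j$ or commutes with $\cM_j$, then $f_V$ is constant. This disposes of the terms $H_j$. Each $V=V_i$ is a sum of at most $b^2$ products $A\otimes B$ across the cut after $\cK_j$, with $\norm A\norm B\le\norm V$. In a Schmidt basis of $x$ with weights $p_m$, such a product contributes
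\[\sum_{m,n}p_m^{1/2+\lambda}p_n^{1/2-\lambda}A_{mn}B_{mn}\]
to $f_V(\lambda)$. For $\re\lambda=\pm\frac12$ this is at most $\norm A\norm B$ in modulus, by Cauchy--Schwarz. On the imaginary axis $|f_V|\le\norm V$. The three lines theorem gives $|f_V(\lambda)|\le b^{4|\re\lambda|}\norm V$ for $|\re\lambda|\le\frac12$. In particular $|f_V|\le e\norm V$ on the disc of radius $1/(4\log b)$.

For real $\lambda$ we have $\overline{f_V(\lambda)}=f_V(-\lambda)$, so only even powers occur in the Taylor series of $\re f_V$. Since $2a\log b\le\frac12$, Cauchy's estimates yield
\[|\re f_V(a/2)-f_V(0)|\le e\norm V\sum_{k\ge1}(2a\log b)^{2k}\le15\,(a\log b)^2\norm V .\]
Together with \eqref{eq:energy}, this is the first inequality in \eqref{eq:var}.
\end{proof}

\section{The split property along the interface}\label{sec:split}

Let $X_n=[-n,n]\times[0,n]$. These boxes increase to $U$.

\begin{proposition}\label{prop:area}
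There is a $\lambda_0>0$ such that, for every $n$, the density matrix of $\chi$ on $X_n$ has an eigenvalue at least $\lambda_0$.
\end{proposition}
\begin{proof}
Let $\ell$ be a large integer, to be chosen independently of $n$, and put $q=\ell^7$. The function $\eps$ and the constants $C$ below depend on neither $\ell$ nor $n$.

\emph{Geometry.} For $1\le j<q$, let $Y_j$ be the set of sites within distance $3\ell(j-1)$ of $Y_1=X_n$. The shell $\Sigma=Y_{q-1}\setminus Y_1$ has width $w\le3\ell^8$. Put
\[m(z)=\max\{|z_1|,\dist(z,\Sigma)\}.\]
If $m(z)\le t$, then $z_1$ takes at most $2t+1$ values and $z_2$ at most $2(2t+w)$ values. For $2t\le n$ this holds because $z$ is within distance $t$ of one of the two horizontal bands of $\Sigma$. For $2t>n$ it holds because $-w-t\le z_2\le n+w+t$. Hence
\begin{equation}\label{eq:count}
\#\{z:m(z)\le t\}\le Ct^9\qquad(t\ge\ell).
\end{equation}
Consequently $\delta_\ell:=\sum_z\eps(\max\{\ell,m(z)\})$ tends to zero as $\ell\to\infty$, uniformly in $n$.

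The space $\cK=\cA_{Y_{q-1}}\Omega$ is a finite-dimensional module over $\cA_{Y_{q-1}}$. So $\cK=\cK_1\otimes\dots\otimes\cK_q$, where $\cK_1$ is the spin space of $Y_1$, $\cK_j$ is that of $Y_j\setminus Y_{j-1}$ for $1<j<q$, and $\cK_q$ is a multiplicity space. Let $P$ be the projection onto $\cK$. For $B$ supported outside $Y_{q-1}$, the operator $PBP$ acts on $\cK_q$ only. The series $\sum_zPh_zP$ converges absolutely, since $h_zA\Omega=[h_z,A]\Omega$ and $\dim\cK<\infty$. By \eqref{eq:parent},
\begin{equation}\label{eq:compressed}
\sum_zPh_zP\ge\Delta(1-\proj\Omega)\qquad\text{on }\cK .
\end{equation}

\emph{A modified Hamiltonian.} We replace each $h_z$ by a local operator $h_z'$, as follows.
\begin{enumerate}
\item If $m(z)\le\ell$, let $h'_z=\EE_{B_\ell(z)}h_z$.
\item If $m(z)>\ell$ and $\dist(z,\Sigma)>|z_1|/2$, let $h_z'=\EE_{B_t(z)}h_z$ with $t=\dist(z,\Sigma)-1$. Here $t+1\ge m(z)/2$.
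\item For the remaining sites, let $h_z'=\bar h_z$ as in lemma \ref{lem:onsite}. There are finitely many of them, and they satisfy $|z_1|=m(z)>\ell$.
\end{enumerate}
In all three cases, both $h_z-h_z'$ and $\chi(h_z')$ are bounded above by $\eps(\max\{\ell,m(z)\})$. The series $H=\sum_zPh_z'P$ converges absolutely, and \eqref{eq:compressed} gives
\begin{equation}\label{eq:H}
H\ge\Delta(1-\proj\Omega)-\delta_\ell,\qquad\ip\Omega{H\Omega}\le\delta_\ell .
\end{equation}

A term of the second kind is supported inside $Y_1$ or outside $Y_{q-1}$. A term of the third kind is a sum of on-site operators. Only terms of the first kind couple different factors $\cK_j$, and each couples at most two consecutive ones. By \eqref{eq:count} there are at most $C\ell^9$ of them. Thus $H$ has the form required in lemma \ref{lem:var}, with $b=d^{(2\ell+1)^2}$ and $\sum_i\norm{V_i}\le C\ell^9$. Take $a_0=8/(q-1)$. For large $\ell$ we have $a_0\log b\le\frac14$, and
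\begin{equation}\label{eq:small}
15\,(a_0\log b)^2\sum_i\norm{V_i}\le C\,\ell^{-14}\ell^4\ell^9=C/\ell .
\end{equation}

Let $\Pi$ be the product of the $1-n_z$ over all $z\in\Sigma$ with $|z_1|>\ell$. By proposition \ref{prop:decay}, $\norm{(1-\Pi)\Omega}^2\le\delta_\ell$. By \eqref{eq:count}, the rank of $\Pi$ on the spin space of $\Sigma$ is at most a number $r$ that depends on $\ell$ but not on $n$.

We now fix $\ell$ so large that $\norm{(1-\Pi)\Omega}\le\frac1{20}$, and that every unit vector with $\ip x{Hx}\le\delta_\ell+C/\ell$ is within $\frac1{20}$ of $\Omega$ up to a phase. This is possible by \eqref{eq:H}.

\emph{The entropy bound.} Let $\zeta$ be a normalized ground vector of $H$. Its energy is at most $\delta_\ell$, so we may assume $\norm{\zeta-\Omega}\le\frac1{20}$. Let $\lambda>0$ be the largest eigenvalue of the unnormalized marginal of $\Pi\zeta$ on $Y_1$, and let $e_1\in\cK_1$ be a corresponding unit eigenvector. Let $\Pi_j$ be the factor of $\Pi$ on $Y_j\setminus Y_1$, and $r_j\le r$ its rank. As trial matrices we take
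\[\rho_j'=\proj{e_1}\otimes\Pi_j/r_j\qquad(j<q),\]
and for $\rho_q'$ the projection onto the line through $(\proj{e_1}\otimes\Pi)\zeta$. Then $\nu\ge\lambda^{1/2}r^{-a_0(q-1)/2}=\lambda^{1/2}r^{-4}$. Lemma \ref{lem:var} and \eqref{eq:small} provide a unit vector $x$ with $\norm{x-\Omega}\le\frac1{20}$, and an index $j<q$ with
\[S:=S_j(x)\le1+2\log r+\tfrac14\log(1/\lambda).\]

Let $P'$ be the spectral projection of the marginal of $x$ on $Y_j$ for the eigenvalues that are at least $e^{-2S}$. Markov's inequality gives $\norm{P'x}^2\ge\frac12$, and the rank $k$ of $P'$ satisfies
\begin{equation}\label{eq:rank}
k\le e^{2S}\le e^2r^4\lambda^{-1/2}.
\end{equation}
Both $\Pi\zeta$ and $\Pi\Omega$ are within $\frac3{20}$ of $x$. Hence $\norm{P'\Pi\zeta}\ge\frac12$ and $\norm{P'\Pi\Omega}\ge\frac12$.

For any vector $y$, the largest eigenvalue of the marginal of $\Pi y$ on $Y_j$ is at most $r$ times the largest eigenvalue of its marginal on $Y_1$. Indeed, every vector in $\cK_1\otimes\operatorname{ran}\Pi_j$ has Schmidt rank at most $r$. With $y=\zeta$ this gives $\frac14\le kr\lambda$. Combining this with \eqref{eq:rank}, we get $\lambda^{-1/2}\le4e^2r^5$ and then $k\le4e^4r^9$.

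Now take $y=\Omega$. The marginal of $\Pi\Omega$ on $Y_1$ has an eigenvalue at least $1/(4kr)$, and it is dominated by the marginal of $\Omega$. So $\lambda_0=1/(16e^4r^{10})$ has the required property.
\end{proof}

The passage to the split property follows the idea of \cite{Matsui}.

\begin{proposition}\label{prop:typeI}
The factors $\pi_\chi(\cA_U)''$ and $\pi_\chi(\cA_D)''$ are of type I.
\end{proposition}
\begin{proof}
Proposition \ref{prop:area} gives minimal projections $E_n\in\cA_{X_n}$ with $\chi(E_n)\ge\lambda_0$. The vector state of $E_n\Omega/\norm{E_n\Omega}$ is a product between $X_n$ and its complement. Its distance to $\chi$ is at most $2\sqrt{1-\lambda_0}$. A weak$^*$ limit point of these states has the form $\varphi_U\otimes\varphi_D$, and its distance to $\chi$ is less than $2$. It is therefore not disjoint from $\chi$. So the irreducible representation $\pi_\chi$ is contained in $\pi_{\varphi_U}\otimes\pi_{\varphi_D}$.

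We obtain a normal surjection from $\pi_{\varphi_U}(\cA_U)''\,\bar\otimes\,\pi_{\varphi_D}(\cA_D)''$ onto $B(\cH_\chi)$. Its kernel on each tensor factor is given by a central projection. It thus descends to $\pi_\chi(\cA_U)''\,\bar\otimes\,\pi_\chi(\cA_D)''$, and there it is injective because this algebra is a factor. A tensor product of factors is of type I only if both factors are \cite[theorem V.2.30]{Takesaki}.
\end{proof}

\section{Comparing states on cones}\label{sec:cones}

For pure states $\varphi,\varphi'$ and $S\subset\ZZ^2$, we write $\varphi\sim_S\varphi'$ if the restriction of $\varphi-\varphi'$ to $\cA_{S\setminus\Lambda_n}$ tends to zero in norm. Restrictions of pure states to $\cA_S$ are factor states. By \cite[corollary 2.6.11]{BR}, $\varphi\sim_S\varphi'$ therefore holds if and only if $\pi_\varphi(A)\mapsto\pi_{\varphi'}(A)$ extends to an isomorphism $\pi_\varphi(\cA_S)''\to\pi_{\varphi'}(\cA_S)''$. In particular, the relation holds when $\varphi\cong\varphi'$, and it is preserved by automorphisms that map $\cA_S$ onto itself.

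We write $S\Subset S'$ if $\sum_{z\in S,\,z'\notin S'}F_\phi(|z-z'|)<\infty$ for all $\phi$. This is equivalent to $(S')^c\Subset S^c$. We have
\begin{equation}\label{eq:nested}
\Gamma_s^\sigma\Subset\Gamma_{s+1}^\sigma,\qquad U\setminus\Gamma_{s+1}\Subset U\setminus\Gamma_s,\qquad D\setminus\Gamma_{s+1}\Subset D\setminus\Gamma_s ,
\end{equation}
because in each case $\dist(z,(S')^c)$ grows linearly in $|z|$ for $z\in S$.

\begin{lemma}\label{lem:sim}
Let $\varphi$ and $\varphi'$ be pure states.
\begin{enumerate}
\item If $\sum_{z\in S}\varphi(n_z)<\infty$, then $\varphi\sim_S\omega_0$.
\item If $S\Subset S'$ and $\varphi\sim_{S'}\varphi'$, then $\varphi\circ\gamma\sim_S\varphi'\circ\gamma$ for every LGA $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a finite set $X$, the distance between $\varphi$ and $\omega_0$ is at most $2(\sum_{z\in X}\varphi(n_z))^{1/2}$. This gives item 1. For item 2, fix $m$. By \eqref{eq:LR}, $\gamma$ maps the unit ball of $\cA_{S\setminus\Lambda_n}$ to within $o(1)$ of the unit ball of $\cA_{S'\setminus\Lambda_m}$ as $n\to\infty$. Now let $m\to\infty$.
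\end{proof}

Proposition \ref{prop:decay} and lemma \ref{lem:sim} show that, for every $t$,
\begin{equation}\label{eq:bulkcones}
\chi\sim_{\Gamma_t}\omega_0,\qquad\psi\sim_{\Gamma_t^L}\omega_-,\qquad\psi\sim_{\Gamma_t^R}\omega_+ .
\end{equation}

\begin{lemma}\label{lem:haag}
If $\pi$ is the GNS representation of an SRE state, then $\pi(\cA_{(\Gamma_s^\sigma)^c})'\subset\pi(\cA_{\Gamma^\sigma_{s+2}})''$.
\end{lemma}
\begin{proof}
Write $\pi=\pi_0\circ\gamma$, where $\pi_0=\pi_{\omega_0}$ and $\gamma$ is an LGA, and put $S_i=\Gamma^\sigma_{s+i}$. Let $u\in\pi(\cA_{S_0^c})'$ with $\norm u\le1$, and let $\delta>0$.

Since $S_1^c\Subset S_0^c$, the bound \eqref{eq:LR} for $\gamma^{-1}$ gives an $n$ such that $\norm{[u,\pi_0(A)]}\le\delta\norm A$ for all $A\in\cA_{S_1^c\setminus\Lambda_n}$. Average $u$ over the unitary groups of increasing finite subsets of $S_1^c\setminus\Lambda_n$, and take a weak limit point $u_1$. Then $\norm{u_1-u}\le\delta$ and, because $\omega_0$ is a pure product state,
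\[u_1\in\pi_0(\cA_{S_1^c\setminus\Lambda_n})'=\pi_0(\cA_{S_1\cup\Lambda_n})''.\]

Since $S_1\Subset S_2$, for large $m$ the automorphism $\gamma^{-1}$ maps the unit ball of $\cA_{S_1\cup\Lambda_n}$ to within $\delta$ of the unit ball of $\cA_{S_2\cup\Lambda_m}$. By Kaplansky's density theorem and weak compactness, $u_1$ is within $\delta$ of some $u_2\in\pi(\cA_{S_2\cup\Lambda_m})''$.

Averaging over the unitary group of $\cA_{\Lambda_m\setminus S_2}$ fixes $u$ and sends $u_2$ into $\pi(\cA_{S_2})''$. So $u$ is within $2\delta$ of $\pi(\cA_{S_2})''$, and $\delta$ was arbitrary.
\end{proof}

\section{Matching the indices}\label{sec:match}

From now on $\omega_-$, $\omega_+$ and $\psi$ are $G$-invariant. Choose automorphisms $\eta_g^{\sigma,\pm}$ for $\omega_\pm$ as in subsection \ref{sec:indices}, with a common $s$, and let $\hat\beta_g^\pm$ be the automorphisms \eqref{eq:hat}. For the interface we use the left half of the data of $\omega_-$ and the right half of the data of $\omega_+$:
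\[\eta_g^L=\eta_g^{L,-},\qquad\eta_g^R=\eta_g^{R,+},\qquad\hat\beta_g=\eta_g^L\eta_g^R\beta_g^U .\]
The identities \eqref{eq:factor} are algebraic, so they also hold for this choice. The next proposition is where the split property enters.

\begin{proposition}\label{prop:defect}
We have $\psi\circ\hat\beta_g\cong\psi$ for all $g\in G$.
\end{proposition}
\begin{proof}
Partition $\ZZ^2$ into the four sectors
\[S_1=\Gamma_{s+1}^L,\qquad S_2=\Gamma^R_{s+1},\qquad S_3=U\setminus\Gamma_{s+1},\qquad S_4=D\setminus\Gamma_{s+1}.\]
By \eqref{eq:bulkcones}, $\pi_\chi(\cA_S)''$ is of type I for every $S\subset\Gamma_{s+1}$. This covers $S_1$ and $S_2$. It also shows that $\pi_\chi(\cA_U)''$ is the tensor product of $\pi_\chi(\cA_{U\cap\Gamma_{s+1}})''$ and $\pi_\chi(\cA_{S_3})''$. The latter is then of type I by proposition \ref{prop:typeI}, and the same argument applies to $S_4$. Hence the restriction of $\pi_\chi$ to each $\cA_{S_i}$ is a multiple of an irreducible representation $\pi_i$.

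We claim that $\psi\circ\hat\beta_g\sim_{S'}\psi$ for each of the larger sectors $S'=\Gamma^L_{s+2}$, $\Gamma^R_{s+2}$, $U\setminus\Gamma_s$ and $D\setminus\Gamma_s$. On $U\setminus\Gamma_s$ the automorphism $\hat\beta_g$ equals $\beta_g$, which preserves $\psi$. On $D\setminus\Gamma_s$ it is the identity. For $S'=\Gamma^R_{s+2}$, it maps $\cA_{S'}$ onto itself and agrees there with $\hat\beta_g^+$. So \eqref{eq:bulkcones} and \eqref{eq:hat} give
\[\psi\circ\hat\beta_g\ \sim_{S'}\ \omega_+\circ\hat\beta_g^+\ \sim_{S'}\ \omega_+\ \sim_{S'}\ \psi .\]
The left cone is treated in the same way.

By \eqref{eq:nested} and lemma \ref{lem:sim}, the pure state $\varphi=\psi\circ\hat\beta_g\circ\alpha^{-1}$ satisfies $\varphi\sim_{S_i}\chi$ for all $i$. So $\pi_\varphi$ also restricts to a multiple of $\pi_i$ on each $\cA_{S_i}$. Any representation of $\cA=\bigotimes_i\cA_{S_i}$ with this property is a multiple of $\bigotimes_i\pi_i$. Since $\pi_\varphi$ and $\pi_\chi$ are irreducible, $\varphi\cong\chi$. Composing with $\alpha$ finishes the proof.
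\end{proof}

For $\varphi\in\{\omega_-,\psi,\omega_+\}$ put $\cM_\sigma(\varphi)=\pi_\varphi(\cA_{\Gamma_{s+3}^\sigma})''$. These are two commuting factors. A \emph{localized system} for $\varphi$ is a choice of implementers $W_g$ and $u_\sigma(g,h)$ in $\pi_\varphi$, and of $v$ and $K_g^\sigma$ in the translation invariant case, such that $u_\sigma(g,h)$ and $K_g^\sigma$ lie in $\pi_\varphi(\cA_{\Gamma^\sigma_{s+2}})''$.

For such a system, $\Ad(W_g)$ preserves $\cM_\sigma(\varphi)$. Also $v^*u_\sigma(g,h)v\in\cM_\sigma(\varphi)$, since $\tau^{-1}(\Gamma^\sigma_{s+2})\subset\Gamma_{s+3}^\sigma$. Thus \eqref{eq:c3} and \eqref{eq:c2} define elements $c_3^\sigma(\varphi)$ and $c_2^\sigma(\varphi)$ of $\cM_\sigma(\varphi)$. Here and below, statements about $c_2$ refer to the translation invariant case.

\begin{lemma}\label{lem:LR}
For a localized system, $c_3^\sigma$ and $c_2^\sigma$ are scalars, and $c_3^Lc_3^R$ and $c_2^Lc_2^R$ are coboundaries.
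\end{lemma}
\begin{proof}
By \eqref{eq:factor} and irreducibility, there are phases $\theta(g,h)$ and $\theta(g)$ with
\[u_L(g,h)u_R(g,h)=\theta(g,h)\,W_gW_hW_{gh}^*,\qquad K_g^LK_g^R=\theta(g)\,v^*W_gvW_g^* .\]
All factors with index $L$ commute with all factors with index $R$. So $c_3^Lc_3^R$ and $c_2^Lc_2^R$ are given by \eqref{eq:c3} and \eqref{eq:c2}, with $u_\sigma$ and $K^\sigma$ replaced by these products. The operators $W$ and $v$ then cancel, which leaves
\[c_3^Lc_3^R(g,h,k)=\frac{\theta(g,h)\theta(gh,k)}{\theta(g,hk)\theta(h,k)},\qquad c_2^Lc_2^R(g,h)=\frac{\theta(g)\theta(h)}{\theta(gh)} .\]
In particular both products are scalars. Each $c_n^\sigma$ therefore lies in $\cM_L\cap\cM_R=\CC$.
\end{proof}

The implementers of $\xi^\sigma_{g,h}$ and $\kappa^\sigma_g$ commute with the observables outside $\Gamma_s^\sigma$. By lemma \ref{lem:haag}, the operators of subsection \ref{sec:indices} thus form localized systems for $\omega_-$ and $\omega_+$.

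\begin{lemma}\label{lem:transport}
There is a localized system for $\psi$ with $c_n^L(\psi)=c_n^L(\omega_-)$ and $c_n^R(\psi)=c_n^R(\omega_+)$ for $n=2,3$.
\end{lemma}
\begin{proof}
Proposition \ref{prop:defect} provides $W_g$, and $\tau$-invariance of $\psi$ provides $v$. By \eqref{eq:bulkcones} there is an isomorphism $\iota:\cM_R(\omega_+)\to\cM_R(\psi)$ with $\iota(\pi_{\omega_+}(A))=\pi_\psi(A)$. Define $u_R(g,h)$ and $K_g^R$ for $\psi$ as the images under $\iota$ of the corresponding operators for $\omega_+$. They lie in $\pi_\psi(\cA_{\Gamma^R_{s+2}})''$. They implement $\xi^R_{g,h}$ and $\kappa_g^R$ on $\cA_{\Gamma^R_{s+3}}$ and commute with the observables outside this cone. Hence they implement these automorphisms on all of $\cA$.

The isomorphism $\iota$ intertwines the two maps $\Ad(W_g)$, because both are normal extensions of the same automorphism $\eta_g^R\beta_g^U$ of $\cA_{\Gamma^R_{s+3}}$. For the same reason it intertwines the two maps $\Ad(v^*)$ on the von Neumann algebra of $\Gamma^R_{s+2}$. Applying $\iota$ to \eqref{eq:c3} and \eqref{eq:c2} gives $c_n^R(\psi)=c_n^R(\omega_+)$. The left half is constructed from $\omega_-$ in the same way.
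\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Theorem \ref{thm:split} is the combination of propositions \ref{prop:decay} and \ref{prop:typeI}.

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $n=3$, or $n=2$ in the translation invariant case. By lemma \ref{lem:transport},
\[\frac{c_n^R(\omega_+)}{c_n^R(\omega_-)}=\frac{c_n^L(\psi)\,c_n^R(\psi)}{c_n^L(\omega_-)\,c_n^R(\omega_-)} .\]
By lemma \ref{lem:LR}, the numerator and the denominator on the right are coboundaries. Hence $[c_n^R(\omega_+)]=[c_n^R(\omega_-)]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:edge}]
We first check that $\psi$ converges to $\omega$ as in definition \ref{def:interface}. If not, there are an $r$ and sites $z^{(k)}$ with $z_1^{(k)}\to\infty$ such that $\psi-\omega$ stays bounded away from zero on $B_r(z^{(k)})$. Translate by periods of $\Phi$ so that the $z^{(k)}$ move into a fixed finite set. The translates of $\delta_{\Phi'}$ converge to $\delta_\Phi$ on local observables. So any weak$^*$ limit point of the translates of $\psi$ is a ground state of $\Phi$. It differs from $\omega$, which is periodic. This contradicts uniqueness.

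Next we turn the edge into an interface. Stack with a second system whose on-site space is $\overline{\CC^d}\oplus\CC$, carrying the conjugate representation plus the trivial one. This space has an invariant unit vector $e_+$. The stacked on-site space has an invariant unit vector $e_-$, namely the maximally entangled vector in $\CC^d\otimes\overline{\CC^d}$.

Let $\omega_-$ be the product state of the vectors $e_-$, and let $\omega_+$ be $\omega$ stacked with the product state of the vectors $e_+$. These are gapped ground states of the on-site interaction $1-\proj{e_-}$, and of $\Phi$ plus the on-site interaction $1-\proj{e_+}$, respectively. Consider the state that equals $\omega_-$ on $L$, and $\psi$ stacked with the vectors $e_+$ on $R$. It is a gapped ground state of $\Phi'$ plus the corresponding on-site terms. So it is a $G_0$-invariant gapped interface between $\omega_-$ and $\omega_+$, and it is $\tau$-invariant if $\psi$ is.

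The indices of $\omega_-$ vanish, and those of $\omega_+$ are the indices of $\omega$. Theorem \ref{thm:main} for the group $G_0$ gives both statements.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:finite}]
Suppose that the difference is at least $\Delta>0$ along a subsequence. The ground states $\psi_n$ are then unique, hence $G$-invariant, and they satisfy \eqref{eq:gap} with $\delta_\Phi$ replaced by $[H_n,\,\cdot\,]$. Pass to a further subsequence along which the $\psi_n$ converge on all local observables in $R$, and the terms of $H_n$ converge for every finite support in $R$. The limit is a $G$-invariant gapped ground state of an interaction $\Phi'$ as in theorem \ref{thm:edge}. In the vertically periodic case it is also $\tau$-invariant. This contradicts theorem \ref{thm:edge}.
\end{proof}

\end{document}
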